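\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title{Proof of a Dilute Liquid State for Bosons near Zero Scattering Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bosons at zero temperature are predicted to pass continuously from a gas to a
self-bound liquid when the scattering length $a$ goes through zero. We derive
this from the many-body Schr\"odinger equation in three dimensions. To leading
order, the energy per particle at density $\rho$ is the minimum of
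$4\pi as+Ds^2/6$ over $s\ge\rho$, where $D$ is the three-body scattering
hypervolume. For $a<0$ the particles gather at the density $12\pi|a|/D$, and
bound droplets of order $a^{-2}$ particles condense completely into a minimizer
of the cubic-quintic Gross-Pitaevskii functional. The proof requires a stability
condition, which we verify for an open class of soft pair potentials. For these,
no three-body force is put into the Hamiltonian.
\end{abstract}

\maketitle

At zero temperature $^4$He is a liquid, while spin-polarized hydrogen remains a
gas. Variational calculations by Miller, Nosanow and Parish \cite{MNP} indicated
that, for bosons, one behavior turns into the other continuously as the mass is
varied. Zwerger \cite{Zw} placed the transition at the point where the scattering
length $a$ vanishes. Building on Tan's three-body scattering hypervolume $D$
\cite{Tan} and on a proposal of Bulgac \cite{Bu}, he predicted that just beyond
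this point there is a liquid of density proportional to $|a|/D$, held up by
triple collisions (see also \cite{Me,SSY}). To our knowledge this has not been
proved for any pair potential. Here we prove it for an open class of pair
potentials, and we show that small droplets of the liquid exhibit complete
Bose-Einstein condensation (BEC).

The rigorous theory of dilute bosons deals mainly with the gas. The formula
$4\pi a\rho$ for the energy per particle holds for nonnegative potentials
\cite{Dy,LY}, for which the next order is also known \cite{FS,BBCOS}. It has been
extended to potentials with $a>0$ and a shallow or narrow negative part
\cite{Lee,Yin}. For $a<0$ it is known that sufficiently many particles bind
\cite{Se}, but not at what density or with what energy. A term of order $\rho^2$
per particle was derived by Nam, Ricaud and Triay \cite{NRT} from a nonnegative
three-body potential, and Visconti \cite{Vi} added a nonnegative pair potential.
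Attractive condensates in one and two dimensions are treated in \cite{Ng}, again
with a separate three-body repulsion. Planar bosons with point interactions bind
as well, but their energy grows exponentially with the particle number
\cite{FrS}.

What makes $a=0$ hard is that the repulsion is nowhere visible in the
Hamiltonian. The kinetic and potential energies per particle are each of order
$\rho$, and they cancel. The remainder, of order $\rho^2$, has no evident sign,
and it has to be controlled in clusters of every size. We deal with this by
rewriting the energy as a sum of nonnegative local terms. We then follow the idea
by which Lieb and Seiringer \cite{LS} proved BEC in traps. The interaction energy
is confined to small balls around the particles, and the rest of the kinetic
energy forces the wave function to vary slowly in one variable when the others
are fixed. We use this idea both to compute the energy and to prove BEC.

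The model is as follows, with $\hbar^2/2m=1$. Let $v$ be bounded, radial and
supported in the unit ball of $\R^3$. We assume that it has scattering length
zero and no two-body bound state, i.e., that there is a radial function $f$ with
\[
2\Delta f=vf,\qquad f>0,\qquad f(x)=1\ \text{ for }|x|\ge1 .
\]
Let $U$ be bounded, radial and supported in the unit ball, with
$\int Uf^2=8\pi$. Then $v+aU$ has scattering length $a+O(a^2)$, and we consider
\[
H_a=-\sum_{i=1}^N\Delta_i+V+a\sum_{i<j}U(x_i-x_j),\qquad
V=\sum_{i<j}v(x_i-x_j)+\sum_{i<j<k}W(x_i,x_j,x_k).
\]
Our main interest is $W=0$, but the proofs allow any bounded, symmetric,
translation invariant $W$ that vanishes on triples of large diameter. Wave
functions $\Psi$ are real, symmetric and normalized. We write $H_a[\Psi]$ for the
energy, $X=(x_1,\dots,x_N)$, and $\langle\cdot\rangle$ for the expectation with
respect to $\Psi(X)^2dX$. A superscript, as in $X^i$, lists particles that have
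been deleted.

Put $F=\prod_{i<j}f(x_i-x_j)$ and $b_{ij}=(\nabla\log f)(x_i-x_j)$. Then
\begin{equation}\label{T}
H_0F=F\sum_{i<j<k}T(x_i,x_j,x_k),\qquad
T=W-2(b_{12}\cdot b_{13}+b_{21}\cdot b_{23}+b_{31}\cdot b_{32}).
\end{equation}
The {\it scattering hypervolume} is defined, with $N=3$, by
\begin{equation}\label{D}
D=\inf_\Phi\int F^2\big(|\nabla\Phi|^2+T\Phi^2\big)\,dx_2\,dx_3 .
\end{equation}
Here $\Phi$ is translation invariant, $\Phi-1$ is smooth and compactly supported
in the relative coordinates, and $\nabla$ acts on all three particles.

Some hypothesis on larger clusters is needed, since they can bind even when
$a>0$ \cite{Ba}. Let $t_i$ be the distance from $x_i$ to its nearest neighbor,
and let $m_i(R)$ be the number of other particles within distance $R$ of $x_i$.
Set
\[
A_i=\nabla_i\log f(t_i),\qquad \MM=\sum_i m_i(2)\,\one\big(m_i(2)\ge2\big).
\]
If $Z=(Z_1,\dots,Z_N)$ is a bounded vector field on $\R^{3N}$ with bounded
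distributional divergence, partial integration gives
\begin{equation}\label{rep}
H_0[\Psi]=\int\ee,\qquad \ee=|\nabla\Psi-Z\Psi|^2+\LL\Psi^2,\qquad
\LL=V-\Div Z-|Z|^2 .
\end{equation}
We call $H_0$ {\it locally stable} if there are constants $\gamma>0$, $R_0$ and,
for every $N$, such a field, translation invariant and covariant under
permutations, with three properties:

(i) $Z=A$ for $N\le2$.

(ii) If the particles form two groups more than $R_0$ apart, then $Z$ is given
on each group as if the other were absent.

(iii) $\LL\ge\gamma\,(\MM+|Z-A|^2)$ almost everywhere.

\noindent We may take $R_0$ larger than the ranges of the potentials, so that
$\LL$ is additive over the groups in (ii).

Let $e(\rho,a)$ be the ground state energy per particle in the thermodynamic
limit of Dirichlet cubes at density $\rho$. Let $E(N,a)$ be the infimum of the
spectrum of $H_a$ in all of space.

{\it THEOREM 1 (Equation of State). If $H_0$ is locally stable, then $D>0$ and,
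as $\rho+|a|\to0$,
\[
e(\rho,a)=\min_{s\ge\rho}\Big(4\pi as+\frac D6s^2\Big)+o\big((\rho+|a|)^2\big).
\]
In particular, $e(\rho,0)=\frac16D\rho^2(1+o(1))$.}

For $a<0$ the minimum does not depend on $\rho$ as long as $\rho$ is below
$\rho_0=12\pi|a|/D$. To see that the particles do gather at this density, we
define a local density. Given a small $\eps>0$, let
\begin{equation}\label{nu}
\ell=\eps^{-9/10},\qquad K(x)=c\,\ell^{-3}e^{-\sqrt{1+|x/\ell|^2}},\qquad
\nu_X(y)=\sum_iK(y-x_i),
\end{equation}
with $c$ such that $\int K=1$. At densities of order $\eps$, the length $\ell$
lies between the particle spacing $\eps^{-1/3}$ and the healing length
$\eps^{-1}$.

{\it COROLLARY 1 (Self-Bound Liquid). Let $H_0$ be locally stable and let
$a\uparrow0$. Then
\begin{equation}\label{bind}
\lim_{N\to\infty}\frac{E(N,a)}N=-\frac{24\pi^2a^2}{D}\,(1+o(1)).
\end{equation}
For any states whose energy per particle has this asymptotic form, any
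$\theta>0$, and $\eps=|a|$,}
\[
\frac1N\Big\langle\int\nu_X\,\one\big(|\nu_X-\rho_0|>\theta\rho_0\big)\Big\rangle
\to0 .
\]

Droplets whose size is comparable to the healing length are described by
\[
\E_a[u]=\int\Big(|\nabla u|^2+4\pi a\,u^4+\frac D6u^6\Big),\qquad
I(g)=\inf\Big\{\E_{-1}[u]:\int u^2=g\Big\}.
\]
One has $I(g)<0$ exactly when $g$ exceeds a number $g_c>0$ (see Theorem 4).

{\it THEOREM 2 (Condensation of Droplets). Let $H_0$ be locally stable, and let
$a\uparrow0$ with $Na^2\to g\in(0,\infty)$. Then $E(N,a)\to I(g)$. If $g>g_c$
and $H_a[\Psi]\to I(g)$, then
\begin{equation}\label{bec}
\int\sup_u\Big|\int u(x_1)\Psi(x_1,X^1)\,dx_1\Big|^2dX^1\to1 .
\end{equation}
The supremum is over the normalized multiples $u(x)$ of $\varphi(|a|x)$, where
$\varphi\ge0$ is a minimizer for $I(g)$.}

The supremum cannot be omitted, because a free droplet can be anywhere. Eq.\
(\ref{bec}) says that, once the other particles have located the droplet,
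particle 1 is in the corresponding condensate wave function with probability
tending to one.

The next theorem makes these results unconditional for a class of pair
potentials.

{\it THEOREM 3 (Locally Stable Pair Potentials). Let $\eta\in C^\infty(\R^3)$ be
radial and nonincreasing, positive for $|x|<1/2$ and zero otherwise, with
$\int\eta^2=1$. Put $\omega=\eta*\eta$ and $W=0$. For all sufficiently small
$\kappa>0$, the choice
\[
f=e^{-\kappa\omega},\qquad v=-2\kappa\Delta\omega+2\kappa^2|\nabla\omega|^2
\]
gives a locally stable $H_0$. For each such $\kappa$, so does $v=2\Delta f/f$
for every radial $f$ that equals $1$ for $|x|\ge1$ and is close enough to
$e^{-\kappa\omega}$ in $C^2$.}

These potentials are repulsive at the origin and attractive further out. The
parameter $\kappa$ stays fixed in Theorems 1 and 2, and $D$ is the exact
three-body quantity (\ref{D}). Since $\int vf^2=-2\int|\nabla f|^2<0$, we may
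take $U$ to be a negative multiple of $v$. Varying $a$ then amounts to varying
the mass. In that case $H_a\ge0$ for small $a\ge0$. The binding energy per
particle therefore vanishes below a critical mass and, by (\ref{bind}), grows
quadratically above it.

We note that {\it every} $v$ of the kind described above becomes locally stable
if enough three-body repulsion is added. Indeed, $Z=\nabla\log F$ gives
$\LL=\sum T$, and (iii) holds if $T\ge0$ everywhere and $T\ge c>0$ on triples of
diameter at most $4$.

We shall rely on two known results. Part (a) of the next theorem is taken from
\cite{Li,KOPV}, and part (b) is Lemma 2 of \cite{LS}.

{\it THEOREM 4 (Minimizers and Poincar\'e Inequality). (a) The function $I$ is
continuous, zero on an interval $[0,g_c]$ with $0<g_c<\infty$, and strictly
decreasing beyond it. For $g>g_c$, minimizing sequences are precompact in $H^1$
up to translations. The nonnegative minimizers are smooth, uniformly bounded,
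strictly positive, and radial about some center.

(b) Let $\BB\subset\R^3$ be a ball. There is a constant $C$, depending only on
its radius, such that for all measurable $\Omega\subset\BB$ and all
$h\in H^1(\BB)$ with mean value $\bar h$,}
\[
\int_\BB|h-\bar h|^2\le C\int_\Omega|\nabla h|^2
+C\,|\BB\setminus\Omega|^{2/3}\int_\BB|\nabla h|^2 .
\]

{\it Outline of Proof:} Suppose that $a$ and the density are of order $\eps$.
Local stability shows that $\Psi$, divided by the nearest neighbor factor
$f(t_1)$, has a gradient in $x_1$ of order $\eps$ only. It also limits the number
of close pairs and triples (Lemma 1). The energy $D$ of a triple is collected in
a ball of fixed radius (Lemma 2), so the kinetic energy outside small balls
around the particles is left over. Because $\Psi$ varies slowly, a particle can
be displaced by $\ell$ with almost no change in probability. The particles are
therefore distributed locally like a Poisson process, and we can count pairs and
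triples (Lemma 3). This bounds the energy from below by $\E_a$ plus a
nonnegative remainder (Lemma 4). A trial state shows that the remainder tends to
zero (Lemma 5). The remainder controls the gradient of $\Psi/\varphi$ only on an
irregular set, and Theorem 4(b) turns this into BEC. The proof of Theorem 3 is
independent of the rest and comes last. {\it (End of Outline.)}

Until the proof of Theorem 3, $H_0$ is locally stable, and constants $C,c>0$ do
not depend on $N$. Define $\Psi_i=\Psi/f(t_i)$. Then
$c|\Psi|\le|\Psi_i|\le C|\Psi|$ and
$f(t_i)\nabla_i\Psi_i=\nabla_i\Psi-A_i\Psi$. Hence (\ref{rep}) and (iii) give
\begin{equation}\label{coer}
\sum_i\|\nabla_i\Psi_i\|^2+\langle\MM\rangle\le CH_0[\Psi].
\end{equation}

{\it LEMMA 1 (Counting Neighbors). For $r,R\ge1$,
\begin{align}
\langle\#\{i:t_i\le1,\ m_i(R)\ge2\}\rangle&\le CR^3H_0[\Psi],\label{ca}\\
\langle\#\{i:m_i(R)\ge2\}\rangle&\le CR^6H_0[\Psi],\label{cb}\\
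\langle\#\{i:t_i\le r\}\rangle&\le Cr^3\big(R^{-3}N+R^3H_0[\Psi]\big).\label{cc}
\end{align}
For small $|a|$,}
\begin{equation}\label{stab}
H_a\ge\tfrac12H_0-Ca^2N .
\end{equation}

{\it Proof.} For a cube $Q$ of side $4R$ and a point $x\in Q$, the
Poincar\'e-Sobolev inequality gives
\begin{equation}\label{cap}
\int_Qh^2\le CR^3\Big(\int_Q|\nabla h|^2+\int_{Q\cap B(x,1)}h^2\Big).
\end{equation}
Divide $\R^3$ into such cubes. Restrict all integrals to the set where each
particle lies in a prescribed cube, and order the particles in each cube
cyclically.

Let $i\ne k$ be in the same cube, and let $\chi_{ik}$ indicate that some particle
other than $i,k$ is within distance $1$ of $x_i$. This does not depend on $x_k$.
Applying (\ref{cap}) to $\Psi_k$ in the variable $x_k$, with $x=x_i$, we get
\[
\int\chi_{ik}\Psi^2\le CR^3\int\big(|\nabla_k\Psi_k|^2+\one(m_k(2)\ge2)\Psi^2\big).
\]
If the cube holds at least three particles and $t_i\le1$, then $\chi_{ik}=1$ for
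one of the next two particles $k$ after $i$. Summing and using (\ref{coer}), we
find that the expected number of particles with $t_i\le1$ in such cubes is at
most $CR^3H_0[\Psi]$. Next, if $i$ is not alone in its cube, (\ref{cap}) in the
variable $x_i$ gives
\begin{equation}\label{two}
\int\Psi^2\le CR^3\int\big(|\nabla_i\Psi_i|^2+\one(t_i\le1)\Psi^2\big).
\end{equation}
Thus the expected number of all particles in cubes with at least three is at
most $CR^6H_0[\Psi]$. For a random translate of the grid, $B(x_i,R)$ lies in a
single cube with probability $1/8$. This proves (\ref{ca}) and (\ref{cb}).

For (\ref{cc}) with $r=1$ we may assume $R\ge3$. By (\ref{ca}) we need only count
those $i$ that are within distance $1$ of a particle $j$ having no further
neighbor within $R-1$. For fixed $X^i$, the balls $B(x_j,R/3)$ around such $j$
are disjoint, and
\[
\int_{B(x_j,1)}\Psi_i^2\,dx_i\le C\int_{B(x_j,R/3)}
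\big(|\nabla_i\Psi_i|^2+R^{-3}\Psi_i^2\big)dx_i .
\]
Summation gives (\ref{cc}) for $r=1$. The general case follows from (\ref{two})
with $r$ in place of $R$. Finally,
$\sum_{i<j}|U(x_i-x_j)|\le C(\#\{i:t_i\le1\}+\MM)$, so (\ref{cc}) with
$R^3=c/|a|$ gives (\ref{stab}). \hfill QED

By (\ref{stab}) and the finite range of the potentials, the limits defining
$e(\rho,a)$ and the left side of (\ref{bind}) exist by subadditivity.

The next lemma is a three-body relative of Dyson's lemma \cite{Dy,LY,NRT}. For
three particles let $\bar x$ be the center of mass and
$\rr^2=\sum_i|x_i-\bar x|^2$. Let $\mathbb B_R\subset\R^6$ be the set
$\{\rr<R\}$ in the coordinates $(x_2-x_1,x_3-x_1)$.

{\it LEMMA 2 (Localization of the Three-Body Energy). We have $D>0$. For every
$0<\delta<D$ there is an $R_1\ge R_0$ such that, for all $R\ge R_1$, all finite
sets $Y\subset\R^3$ and all real $\psi\in H^1(\R^9)$,
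\begin{equation}\label{dyson}
\int_{{\rm dist}(\bar x,Y)>3R}\big(\one(\rr<R_1)+\delta\,\one(\rr<R)\big)\,\ee
\ \ge\ \frac{D-\delta}{|\mathbb B_R|}
\int_{{\rm dist}(\bar x,Y)>4R}\one(\rr<R)\,\psi^2 ,
\end{equation}
where $\ee$ is the density (\ref{rep}) for $\psi$.}

{\it Proof.} Write $\psi=F\Phi$ and $z=Z-\nabla\log F$. By (i) and (ii), $z$ is
supported in some $\mathbb B_{R_2}$, and so is $T$. From (\ref{T}) and
(\ref{rep}),
\begin{equation}\label{id3}
\ee=F^2\big(|\nabla\Phi|^2+T\Phi^2\big)-\Div(z\psi^2).
\end{equation}
Since $|A-\nabla\log F|^2\le C\MM$, condition (iii) also gives
\begin{equation}\label{pt}
|\nabla\Phi|^2+\MM\Phi^2\le C\ee .
\end{equation}
Therefore $D\ge c\inf\int(|\nabla\Phi|^2+\MM\Phi^2)$. This is positive by the
Sobolev inequality $\|\Phi-1\|_3\le C\|\nabla\Phi\|_2$ in $\R^6$.

We claim that for any $\delta'>0$, if $R\ge R_1$ and $R_1$ is large enough, all
translation invariant $\Phi$ satisfy
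\begin{equation}\label{claim}
\int_{\mathbb B_{R_1}}F^2\big(|\nabla\Phi|^2+T\Phi^2\big)
+\delta'\int_{\mathbb B_R}|\nabla\Phi|^2
\ge\frac{D-\delta}{|\mathbb B_R|}\int_{\mathbb B_R}F^2\Phi^2 .
\end{equation}
Otherwise there are counterexamples with $R_1\to\infty$, normalized so that the
right side is $D-\delta$. The first integral is nonnegative by (\ref{id3}), so
the second is bounded. Hence $\|\Phi-\bar\Phi\|_{L^3(\mathbb B_R)}$ is bounded,
where $\bar\Phi$ is the mean value. The mean of $F^2$ tends to $1$, so
$|\bar\Phi|\to1$, and we may assume $\bar\Phi\to1$. A subsequence converges
weakly in $H^1_{\rm loc}$, and strongly in $L^2_{\rm loc}$, to a function with
$\Phi-1\in L^3$ and $\nabla\Phi\in L^2$. By lower semicontinuity the integral in
(\ref{D}) is at most $D-\delta$ for this function. This is impossible, since
$C_c^\infty$ is dense in $\dot H^1(\R^6)$.

For general $\psi$, choose $0\le\chi(\bar x)\le1$ with $|\nabla\chi|\le1/R$,
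equal to $0$ within distance $3R$ of $Y$ and to $1$ beyond $4R$. Integrate
(\ref{id3}) against $\chi\one(\rr<R_1)$. The divergence term gives
$\int\psi^2z\cdot\nabla\chi$. By (\ref{pt}) and the Poincar\'e inequality on
$\mathbb B_{R_2}$, its modulus is at most $C/R$ times the integral of $\ee$ over
$\{{\rm dist}(\bar x,Y)>3R,\ \rr<R_2\}$. In the other term we drop the center of
mass kinetic energy and use (\ref{claim}) for each $\bar x$. By (\ref{pt}), the
term with $\delta$ on the left of (\ref{dyson}) covers both errors if $\delta'$
is small and $R_1$ is large. \hfill QED

In Lemmas 3 and 4 we consider a sequence $\eps\to0$, with arbitrary $N\ge3$, and
assume
\begin{equation}\label{ass}
|a|\le\eps,\qquad H_0[\Psi]\le C\eps^2N .
\end{equation}
We fix a small $\delta>0$ and set $R=\delta\eps^{-1/3}$, $M=\delta^{-2}$. Terms
$o(\cdot)$ may depend on $\delta$, but constants $C$ do not. By (\ref{coer}) and
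(\ref{cc}),
\begin{equation}\label{small}
\|\nabla_1\Psi_1\|\le C\eps,\qquad \langle\one(t_1\le r)\rangle\le Cr^3\eps
\quad(r\ge1),\qquad \|\Psi-\Psi_1\|^2\le C\eps .
\end{equation}

By a {\it weight} we mean a function $G_X(y)=G(\nu_X(y)/\eps)$, where $G\ge0$ is
a fixed Lipschitz function supported in $[0,2M]$. Let $\lambda(y,X)$ indicate
that no particle of $X$ is within $8R$ of $y$.

{\it LEMMA 3 (Local Poisson Statistics). Let $h(y,X)$ be uniformly bounded and
symmetric in the particles. Suppose that deleting a particle farther than $10R$
from $y$ changes it by $o(1)$, uniformly. Then
\begin{equation}\label{mecke}
\Big\langle\sum_ih(x_i,X^i)\Big\rangle
=\Big\langle\int\nu_X(y)h(y,X)\,dy\Big\rangle+o(N).
\end{equation}
Let $k\le3$, and let $s(y_1,\dots,y_k)\ge0$ be uniformly bounded, translation
invariant, and zero unless all points are within $2R$ of $y_1$. Then for every
weight, with the sum running over distinct indices,}
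\begin{equation}\label{clus}
\Big\langle\sum_{i_1,\dots,i_k}s(x_{i_1},\dots,x_{i_k})\,G_X(x_{i_1})\,
\lambda(x_{i_1},X^{i_1\dots i_k})\Big\rangle
=(1+O(\delta))\int s\,dy_2\cdots dy_k\ \Big\langle\int G_X\nu_X^k\Big\rangle+o(N).
\end{equation}

Eq.\ (\ref{mecke}) is an approximate form of Mecke's characterization of the
Poisson process \cite{Mec}.

{\it Proof.} By (\ref{small}), translating $x_1$ by $y$ changes $\Psi$ in $L^2$,
and hence $\Psi^2$ in $L^1$, by at most $C(\eps^{1/2}+\eps|y|)$. Since
$\eps\ell\to0$,
\[
\langle h(x_1,X^1)\rangle=\Big\langle\int K(y-x_1)h(y,X^1)\,dy\Big\rangle+o(1).
\]
Replacing $X^1$ by $X$ on the right costs $o(1)$, because $R/\ell\to0$. Symmetry
now gives (\ref{mecke}).

Deleting a particle changes $\nu_X$ by at most $C\ell^{-3}=o(\eps)$. Moving $y$
by $10R$ changes $\nu_X(y)$ by a factor $1+o(1)$, since $|\nabla K|\le K/\ell$.
Both operations change a weight by $o(1)$.

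For $k\ge2$, apply (\ref{mecke}) to the index $i_k$. The corresponding $h$ is a
sum over $i_1,\dots,i_{k-1}$ with at most two nonzero terms, owing to the factor
$\lambda$. In the result, replace $\nu_X(y)$ by $\nu_X(x_{i_1})$. Up to $o(N)$
this yields the left side of (\ref{clus}) for $k-1$, with the bounded function
$\eps\int s\,dy_k$ and the weight $G_X\nu_X/\eps$. For $k=1$, (\ref{mecke})
yields $\langle\int\nu_XG_X\lambda\rangle$. Since $R^3M\eps=\delta$,
\[
\int\nu_XG_X(1-\lambda)\le\sum_j\int_{B(x_j,8R)}\nu_XG_X
\le C\delta\sum_jG_X(x_j)+o(N).
\]
One more use of (\ref{mecke}) finishes the proof. \hfill QED

With $R_1$ from Lemma 2, define
\[
\bar\nu_X=\min\{\nu_X,M\eps\},\qquad u_X=\sqrt{\bar\nu_X+\eps^2}-\eps,\qquad
z_X=\frac{\nabla\nu_X}{2(\nu_X+\eps^2)},\qquad
\PP(s)=4\pi as^2+\frac D6s^3,
\]
\[
\RR=\int_{t_1>2R_1}dX\int K(x_1-y)\,\big|\nabla_1\Psi-z_{X^1}(y)\Psi\big|^2dy .
\]
Note that $\int u_X^2\le\int\bar\nu_X\le N$.

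{\it LEMMA 4 (Lower Bound). Assume (\ref{ass}). For small enough $\eps$ we have
$\langle\int(\nu_X-\bar\nu_X)\rangle\le C\delta^4N$ and
\begin{equation}\label{low}
H_a[\Psi]\ge\Big\langle\int\big(|\nabla u_X|^2+\PP(\bar\nu_X)\big)\Big\rangle
+N\RR-C\delta\eps^2N .
\end{equation}
The same inequality holds with $\langle\E_a[u_X]\rangle$ as the first term on
the right.}

{\it Proof.} We omit the subscript $X$ where possible.

{\it Large densities.} For $1\le r\le\ell$, the particles with $m_i(r)\le1$
contribute at most $Cr^{-3}$ to $\nu$. Given $\eps\le s\le2M\eps$, choose $r$ to
make this bound $s/2$. Where $\nu>s$, the other particles contribute at least
$\nu/2$. Thus (\ref{cb}) gives
\begin{equation}\label{weak}
\Big\langle\int\nu\,\one(\nu>s)\Big\rangle\le CN\eps^2/s^2 .
\end{equation}
This proves the first assertion. Let $G\le1$ be a weight that equals $1$ where
$\nu\le M\eps$. Eq.\ (\ref{weak}) also gives
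$\langle\int G\nu^2\rangle\le C\eps N$ and
$\langle\int|G\nu^k-\bar\nu^k|\rangle\le CM^{k-3}\eps^{k-1}N$ for $k=2$. For
$k=3$ we need a one-sided bound without error, and we get it by truncating
higher. Let $\tilde G\le1$ be a Lipschitz cutoff in $\nu/\eps$ that equals $1$ on
$[0,M^{5/4}]$ and $0$ beyond $2M^{5/4}$. The proof of (\ref{clus}) applies to
$\tilde G$, with $O(\delta)$ replaced by $O(R^3M^{5/4}\eps)=O(\delta^{1/2})$, and
(\ref{weak}) holds up to $s=2M^{5/4}\eps$. Consequently,
\begin{equation}\label{cube}
\Big\langle\int\bar\nu^3\Big\rangle-\Big\langle\int\tilde G\nu^3\Big\rangle
\le\frac{(M\eps)^3}{M^{5/4}\eps}
\Big\langle\int\nu\,\one(\nu>M^{5/4}\eps)\Big\rangle
\le C\delta^{3/2}\eps^2N .
\end{equation}
The same bound holds if $\tilde G$ is replaced by
$\hat G=\tilde G\min\{1,(M\eps/\nu)^3\}$, since $\hat G\nu^3=\tilde G\bar\nu^3$.
For $\hat G$, the last step in the proof of Lemma 3 bounds the loss due to
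$\lambda$ by $CR^3\langle\int\tilde G\bar\nu^3\nu\rangle$. Splitting this at
$\nu=M\eps$ and using (\ref{weak}), we find that it is at most
\begin{equation}\label{loss}
C\delta\Big\langle\int\tilde G\bar\nu^3\Big\rangle+C\delta\eps^2N .
\end{equation}

{\it Triples.} Apply Lemma 2 to each triple, with $Y$ the set of the other
particles. In a given configuration, the triples that occur on the left of
(\ref{dyson}) are disjoint, and each is more than $2R$ away from all other
particles. A particle with $t_i>2R_1$ has $Z_i=0$ and belongs to no triple with
$\rr<R_1$. Since $\LL$ is additive and nonnegative,
\[
(1+\delta)H_0[\Psi]\ge N\int_{t_1>2R_1}|\nabla_1\Psi|^2+
\frac{D-\delta}{6|\mathbb B_R|}\Big\langle\sum_{i,j,k}\one(\rr_{ijk}<R)\,
\hat G(x_i)\lambda(x_i,X^{ijk})\Big\rangle .
\]
Now use (\ref{clus}) for $\hat G$, with the error (\ref{loss}), and
$|\mathbb B_R|=c\delta^6\eps^{-2}$. Together with (\ref{ass}) this shows first
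that $\langle\int\tilde G\bar\nu^3\rangle\le C\eps^2N$, and then, by
(\ref{cube}), that
\begin{equation}\label{tri}
H_0[\Psi]\ge N\int_{t_1>2R_1}|\nabla_1\Psi|^2
+\frac D6\Big\langle\int\bar\nu^3\Big\rangle-C\delta\eps^2N .
\end{equation}

{\it Pairs.} By (\ref{coer}) and (\ref{ca}), the terms with
$\lambda(x_j,X^{ij})=0$ contribute $O(\delta^3\eps N)$ to
$\langle\sum_{i\ne j}U(x_i-x_j)\rangle$. For the other terms, fix $X^i$. The balls
$B=B(x_j,R)$ are disjoint, and $\Psi=f(x_i-x_j)\Psi_i$ on them. Let $m$ be the
mean of $\Psi_i$ on $B$, and let $k=\int_B|\nabla_i\Psi_i|^2$. Since
$\|\Psi_i-m\|^2_{L^6(B)}\le Ck$,
\[
\int U(x_i-x_j)\Psi^2dx_i=8\pi m^2+O(|m|\sqrt k+k),\qquad
\frac1{|B|}\int_B\Psi^2dx_i=m^2+O(R^{-3}m^2+k).
\]
After summation and integration, $m^2$ gives at most $CR^{-3}N$ and $k$ gives at
most $C\eps^2N$. Hence
\[
\Big\langle\sum_{i\ne j}U(x_i-x_j)\Big\rangle=\frac{8\pi}{|B|}
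\Big\langle\sum_{i\ne j}\one(|x_i-x_j|<R)\lambda(x_j,X^{ij})\Big\rangle
+O(\delta^3\eps N).
\]
By (\ref{mecke}) and (\ref{weak}), inserting $G(x_j)$ changes the right side by
$O(R^{-3}M^{-2}N)=O(\delta\eps N)$. So (\ref{clus}) yields
\begin{equation}\label{pair}
\Big\langle\sum_{i<j}U(x_i-x_j)\Big\rangle
=4\pi\Big\langle\int\bar\nu^2\Big\rangle+O(\delta\eps N).
\end{equation}

{\it The remaining kinetic energy.} We have $|z_X|\le1/\ell$ and
\begin{equation}\label{zz}
\|z_X-z_{X^1}\|_\infty\le C\ell^{-4}\eps^{-2}=C\eps^{8/5}.
\end{equation}
Expand the square in $\RR$. The cross term is the integral of
$-(K*z_{X^1})(x_1)\cdot\nabla_1\Psi_1^2$ over $\{t_1>2R_1\}$. By (\ref{small}),
extending it to all of $\R^{3N}$ costs at most $C\ell^{-1}R_1^{3/2}\eps^{3/2}$.
We integrate by parts, replace $\Psi_1^2$ by $\Psi^2$ at a cost $C\ell^{-2}\eps$,
and replace $z_{X^1}$ by $z_X$ at a cost $C\ell^{-1}\eps^{8/5}$. All three errors
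are $o(\eps^2)$. By symmetry,
\[
N\RR\le N\int_{t_1>2R_1}|\nabla_1\Psi|^2
+\Big\langle\int\big(\nu|z|^2-\nabla\nu\cdot z\big)\Big\rangle+o(\eps^2N).
\]
The last integrand is at most $-(\nu+\eps^2)|z|^2\le-|\nabla u_X|^2$. With
(\ref{tri}) and (\ref{pair}), this proves (\ref{low}). Finally,
$0\le\bar\nu-u_X^2\le2M^{1/2}\eps^{3/2}$, so
$\int|\PP(\bar\nu)-\PP(u_X^2)|=o(\eps^2N)$. \hfill QED

When we apply Lemma 4, we let $\delta\to0$ so slowly that its conclusions remain
valid and $R_1^3\eps\to0$.

{\it LEMMA 5 (Upper Bound). Let $w\in C_c^\infty(\R^3)$ be real, and let
$\eps\to0$ with $a/\eps\to\alpha$ and $N\eps^2\to\int w^2>0$. There are states
$\Psi$, with all particles in $\eps^{-1}{\rm supp}\,w$, such that
$\limsup H_a[\Psi]\le\E_\alpha[w]$.}

{\it Proof.} Take a trial function $\Phi$ for (\ref{D}), with value $D'$. By
(\ref{id3}) the functional is convex, so we may take $\Phi$ symmetric. Let
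$\vartheta$ be a smooth, symmetric, translation invariant function of four points
that is $0$ if their diameter is below $1$, and $1$ if it is above $2$. Let $u$
be the normalized multiple of $w(\eps x)$, so that $Nu^2\le C\eps$. Put
\[
\Theta=\prod_{i<j<k}\Phi_{ijk}\prod_{i<j<k<l}\vartheta_{ijkl},\qquad J=F\Theta,
\qquad\Psi=\mathcal Z_N^{-1/2}J\prod_iu(x_i),
\]
where $\mathcal Z_N$ normalizes $\Psi$.

Where $J(X^1)\ne0$, the number of particles per unit volume is bounded, so only
boundedly many nontrivial factors involve $x_1$. Therefore
$|J(X)|+F|\nabla_1\Theta|\le C|J(X^1)|$. Moreover, $J$ factorizes over groups
that are more than some fixed distance $L_0$ apart. It follows that
$\mathcal Z_N=(1+O(\eps))\mathcal Z_{N-1}$, and that the one-particle density is
at most $C\eps$. Now fix $x_1,\dots,x_k$ with $k\le3$, and let $\mathcal O$ be
$J^2$ or $F^2|\nabla_1\Theta|^2$. In the state of the other $N-k$ particles, one
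of them comes within $L_0$ of the fixed ones with probability $O(\eps)$. Hence
\begin{equation}\label{marg}
\mathcal Z_N^{-1}\int\mathcal O(X)\prod_{j>k}u(x_j)^2dx_j
=\mathcal O(x_1,\dots,x_k)+O(\eps).
\end{equation}

By (\ref{T}), $H_a[\Psi]=\int F^2|\nabla(\Psi/F)|^2+\langle\sum T+a\sum U\rangle$.
We evaluate this with (\ref{marg}). The terms with $|\nabla u|^2$ tend to
$\int|\nabla w|^2$, and those with $U$ tend to $4\pi\alpha\int w^4$. The function
$\nabla_1\Theta$ vanishes unless two particles are within $L_0$ of $x_1$. For an
upper bound we may therefore multiply it by the number of such pairs. The terms
with $|\nabla\Theta|^2$ and $T$ then give at most
$\frac16D'N^3\int u^6+o(1)=\frac16D'\int w^6+o(1)$. The cross terms are bounded
by $CN^3\|u\|_\infty^4\int|u\nabla u|=O(\eps)$. Finally let $D'\to D$ slowly.
\hfill QED

{\it Proof of Theorem 1 and Corollary 1.} Put $\eps=\rho+|a|$ and pass to a
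subsequence with $a/\eps\to\alpha$ and $\rho/\eps\to s_0$. Let $s>s_0$. Take $w$
supported in a cube of large side $L$, and equal to $\sqrt s$ except in a
boundary layer of unit width. Then $\int w^2>s_0(L+1)^3$, and
\[
\E_\alpha[w]\Big/\int w^2=4\pi\alpha s+Ds^2/6+O(1/L).
\]
Copies of the state of Lemma 5, placed in cubes of side $(L+1)/\eps$, do not
interact, and their density exceeds $\rho$. Leaving some of the cubes empty, we
obtain the upper bound.

For the lower bound, take the ground state in a Dirichlet cube, chosen very large
for each $\eps$. The upper bound and (\ref{stab}) give (\ref{ass}). In a slightly
larger cube, of volume $(1+o(1))N/\rho$, the function $\bar\nu$ has expected mass
$(1-o(1))N$. Outside this cube we use $\PP(s)\ge-C\eps^2s$. Inside it we use
Jensen's inequality for the convex envelope of $\PP$ on $[0,\infty)$, which is
$s\mapsto s\min_{s'\ge s}\PP(s')/s'$. Then (\ref{low}) gives Theorem 1.

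For $a<0$ we have the identity
\[
\PP(s)=-\frac{24\pi^2a^2}D\,s+\frac D6\,s(s-\rho_0)^2 .
\]
With $\eps=|a|$, Lemma 4 applies to all states of energy at most $Ca^2N$. It
gives the lower bound in (\ref{bind}), and Theorem 1 gives the upper bound. For
the states in the Corollary it gives
$\langle\int\bar\nu(\bar\nu-\rho_0)^2\rangle=o(a^2N)$. Since $M\to\infty$ and
$\langle\int(\nu-\bar\nu)\rangle=o(N)$, the last assertion follows. \hfill QED

{\it Proof of Theorem 2.} Take $\eps=|a|$. Lemma 5 gives
$\limsup E(N,a)\le I(g)$, and (\ref{stab}) gives (\ref{ass}) for states of
bounded energy. Put $w_X(x)=\eps^{-1/2}u_X(x/\eps)$. Then $\int w_X^2\le Na^2$
and
\[
\E_a[u_X]=\E_{-1}[w_X]\ge I(Na^2).
\]
So Lemma 4 shows that $E(N,a)\to I(g)$. If $H_a[\Psi]\to I(g)$, it also shows that
$N\RR\to0$ and that $\E_{-1}[w_X]\to I(g)$ in probability. For $g>g_c$, Theorem
4(a) implies that the $H^1$ distance from $w_X$ to the set of nonnegative
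minimizers tends to zero in probability.

From now on we measure lengths in units of $1/\eps$, and rescale $\Psi$, $K$ and
$z$ accordingly. In these units
\begin{equation}\label{three}
\RR\to0,\qquad\|\nabla_1\Psi_1\|\le C,\qquad\|\Psi-\Psi_1\|\to0 .
\end{equation}
Fix $0<\theta<1/4$. By compactness there is an $L$ such that every minimizer
$\varphi$ has a fraction at least $1-\theta$ of its mass within $L$ of its center.
Let $\BB$ be the concentric ball of radius $3L+3$. By compactness and elliptic
regularity, $\log\varphi$ is bounded in $C^2$ on a neighborhood of $\BB$,
uniformly in $\varphi$.

Given $\theta'>0$, $X^1$ and $\varphi$, let $\Omega$ be the set of those
$x\in\BB$ that are farther than $2R_1\eps$ from the particles of $X^1$ and
satisfy
\[
\int K(x-y)\,\one\big(|z_{X^1}(y)-\nabla\log\varphi(x)|\le\theta'\big)\,dy
\ge\tfrac12 .
\]
Call $X^1$ {\it good} if, for some minimizer $\varphi$, at least $(1-2\theta)N$ of
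its particles are within $L+1$ of the center, and $|\BB\setminus\Omega|\le\theta'$.

The probability that $X^1$ is good tends to one. The first condition holds when
$w_X$ is close to $\varphi$, because $\nu\ge u_X^2$ and the width of $K$ tends to
zero. For the second, note that $z_X=\nabla w_X/(w_X+\sqrt\eps)$ wherever
$w_X<\sqrt M/2$. By (\ref{zz}), $z_{X^1}$ is therefore close to
$\nabla\log\varphi$ in measure near $\BB$, and Fubini's theorem shows that the
displayed condition fails only on a small set. The small balls around the
particles have total volume $O(R_1^3\eps)$, which tends to zero.

For good $X^1$, apply Theorem 4(b) to $h=\Psi_1(\cdot,X^1)/\varphi$. On $\Omega$
we have $\Psi_1=\Psi$ and
\[
\varphi^2|\nabla h|^2\le4\int K(x-y)|\nabla_1\Psi-z_{X^1}(y)\Psi|^2dy
+2\theta'^2\Psi^2 .
\]
On all of $\BB$ we have $|\nabla h|^2\le C_\theta(|\nabla_1\Psi_1|^2+\Psi_1^2)$.
By (\ref{three}),
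\begin{equation}\label{near}
\int_{\rm good}dX^1\,\min_{c\in\R}\int_\BB|\Psi-c\varphi|^2dx_1
\le C_\theta\,\theta'^{2/3}+o(1).
\end{equation}

It remains to treat the outside of $\BB$. If $X^1$ is good and $x_1\notin\BB$,
then some ball of radius $L+1$ holds $(1-2\theta)N$ particles, while $x_1$ is
farther than $2L+2$ from a majority of the particles. In any configuration with
such a ball, at most $2\theta N$ particles have the latter property. By symmetry
the event has probability at most $2\theta$. Also, for the optimal $c$ in
(\ref{near}), $\int_{\BB^c}c^2\varphi^2\le2\theta\int\Psi^2dx_1$. Letting
$\eps\to0$ and then $\theta'\to0$, we find that the lower limit of the left side
of (\ref{bec}) is at least $1-C\theta$. Since $\theta$ was arbitrary, this proves
(\ref{bec}). \hfill QED

{\it Proof of Theorem 3.} The field $\nabla\log F$ fails at high density, where
it is too large. We screen it, in the spirit of the random phase approximation,
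and then add a small correction that replaces the local energy at low density by
its positive average.

{\it Step 1: The screened field.} In $L^2(\R^3)$, with inner product
$(\cdot,\cdot)$, let $e_i=\eta(\cdot-x_i)$ and $p_i=(\nabla\eta)(\cdot-x_i)$.
Operators act componentwise on vector valued functions. With
$\omega_{ij}=\omega(x_i-x_j)$ and similar notation for derivatives,
\[
(e_i,e_j)=\omega_{ij},\qquad(e_i,p_j)=\nabla\omega_{ij},\qquad
(p_i,p_j)=-\Delta\omega_{ij},\qquad(e_i,p_i)=0 .
\]
Put $P=\sum_jp_j$ and $\Gamma=\sum_je_j(e_j,\cdot)$. Let $P^i$ and $\Gamma^i$ be
the same sums without $j=i$. With $g_i=\Gamma p_i=\Gamma^ip_i$,
\begin{equation}\label{V}
V=\kappa\sum_i(p_i,P^i)+\kappa^2\sum_iG_i,\qquad
G_i=(p_i,g_i)=\sum_j|\nabla\omega_{ij}|^2 .
\end{equation}
Define
\[
S_i=(1+\kappa\Gamma^i)^{-1},\qquad Z^0_i=-\kappa(e_i,S_iP^i).
\]
Since $S_iP^i$ does not depend on $x_i$, we have
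$\Div Z^0=\kappa\sum_i(p_i,S_iP^i)$. Let $\LL^0=V-\Div Z^0-|Z^0|^2$.

Form {\it clusters} by linking particles at distance less than $1$. Call a cluster
{\it small} if it has at most two particles, and {\it large} otherwise. We write
$\sum'$ for a sum over the particles in large clusters. Functions belonging to
different clusters do not overlap, so $Z^0$ and $\LL^0$ can be computed cluster by
cluster. On a small cluster $S_iP^i=P^i$, so $Z^0=A$ and $\LL^0=0$ there.

Set $q_i=(e_i,(1+\kappa\Gamma)^{-1}P)\in\R^3$ and $J=\sum_iq_ie_i$. Then
$(1+\kappa\Gamma)^{-1}P=P-\kappa J$, and hence
\begin{equation}\label{q}
q_i=\sum_j\nabla\omega_{ij}-\kappa\sum_j\omega_{ij}q_j,\qquad
(P,J)=\sum_i|q_i|^2+\kappa\|J\|^2 .
\end{equation}
Applying $1+\kappa\Gamma^i$ to both sides, one checks that
\[
S_ip_i=p_i-\kappa S_ig_i,\qquad S_iP^i=P^i-\kappa J+\kappa S_i(q_ie_i+g_i).
\]
Let $s_i=(e_i,S_ie_i)$, $\sigma_i=(e_i,S_ig_i)$, $\tau_i=(g_i,S_ig_i)$ and
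$r_i=s_iq_i+\sigma_i$. Then $0\le s_i\le1$, $|\sigma_i|^2\le\tau_i$ and
$\kappa|\sigma_i|\le\|\nabla\eta\|$. The last two identities give
\[
Z_i^0=-\kappa(q_i+\kappa r_i),\qquad
V-\Div Z^0=\kappa^2(P,J)+\kappa^3\sum_i(q_i\cdot\sigma_i+\tau_i).
\]
By (\ref{q}), the terms of order $\kappa^2$ in $\LL^0$ cancel exactly:
\begin{equation}\label{exact}
\kappa^{-3}\LL^0=\|J\|^2+\sum_i\big(\tau_i-q_i\cdot\sigma_i-2s_i|q_i|^2
-\kappa|r_i|^2\big).
\end{equation}
Since $\sum|q_i|^2\le(P,J)$, the right side is at least $\int\Lambda(y)\,dy$,
where
\[
\Lambda=|J|^2-4J\cdot P+\sum_ie_i^2\big(\tau_i-q_i\cdot\sigma_i
+(4-2s_i)|q_i|^2-\kappa|r_i|^2\big).
\]
For $0\le\kappa\le1/12$,
\begin{equation}\label{Lam}
\Lambda\ge-4|P|^2+\sum_ie_i^2\big(\tfrac12\tau_i+|q_i|^2\big).
\end{equation}

{\it Step 2: The average at low density.} Let $\Lambda^0$ be $\Lambda$ evaluated at
$\kappa=0$. It is a sum of terms involving two, three or four distinct particles,
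all within $3/2$ of $y$. Its integral is
\begin{equation}\label{zero}
\int\Lambda^0dy=\sum_{ijkl}\omega_{ij}\nabla\omega_{ik}\cdot\nabla\omega_{jl}
+\sum_{ijk}\omega_{jk}\nabla\omega_{ji}\cdot\nabla\omega_{ki}
+\sum_{ijk}(\omega_{ij}-2)\nabla\omega_{ij}\cdot\nabla\omega_{ik}.
\end{equation}
This vanishes for two particles. So the sum $\Lambda^{\rm p}$ of the two-particle
terms in $\Lambda^0$ has $\int\Lambda^{\rm p}dy=0$. Let $\tilde\Lambda$ equal
$\Lambda^0$ within distance $1/2$ of the small clusters, and $\Lambda$ elsewhere.
Then
\begin{equation}\label{L0}
\kappa^{-3}\LL^0\ge\int(\tilde\Lambda-\Lambda^{\rm p})\,dy .
\end{equation}

Let $Q_y$ be the cube of side $6$ centered at $y$, and let $n=n(y)$ be the number
of particles in it. We claim that the average of
$\Lambda^0(y)-\Lambda^{\rm p}(y)$ over the positions of these particles in $Q_y$
is
\[
d\,n_*,\qquad\text{where}\quad n_*=n(n-1)(n-2),\quad
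d=2\cdot6^{-9}\,\|\eta*\nabla\omega\|^2>0 .
\]
By translation invariance, we may integrate each term over $y$ and over all but
one of its particles, and so use (\ref{zero}). A term integrates to zero if one of
its particles occurs only once, in a factor $\nabla\omega$. Among the terms with
three or four particles, this leaves those with $k=l$ in the first sum and those
of the second sum. Each of them gives $\|\eta*\nabla\omega\|^2$.

For every $n\ge3$ there is therefore a bounded vector field $\xi^y$ on $Q_y^n$,
with zero normal component on the boundary, such that
\[
\Div\xi^y=\Lambda^0(y)-\Lambda^{\rm p}(y)-d\,n_* .
\]
To construct it, let $h_j$ be the average of the right side over all but the
first $j$ of the $3n$ coordinates. Take as $j$th component the primitive of
$h_j-h_{j-1}$ in the $j$th coordinate that vanishes at both ends. We do this for
$y=0$, symmetrize, and translate. We regard $\xi^y$ as a field on $\R^{3N}$ that
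acts on the particles in $Q_y$. Because of the boundary condition, its divergence
has no surface terms.

{\it Step 3: The corrected field.} We shall choose a large $b$, then a large
$n_1\ge b^2$, and then a small $\kappa$. Below, $C$ and $c$ depend only on $\eta$,
while $C'$ may also depend on $b$ and $n_1$. Call $y$ {\it sparse} if
$n(y)\le n_1$ and {\it dense} otherwise. Define $Z=Z^0+\kappa^3\zeta$, where
\[
\zeta_i=-\frac b\kappa Z_i^0-b\int_{\rm sparse}e_i(y)P^i(y)\,dy
+\int_{3\le n(y)\le n_1}\xi_i^y\,dy .
\]
For $N\le2$ we have $\zeta=0$, so (i) holds. Property (ii) holds with $R_0=11$.
Put
\[
\TT=\int_{n(y)\ge3}n(y)^2dy+{\sum_i}'|q_i|^2 .
\]
A particle in a large cluster has $m_i(2)\ge2$, so
$\sum'1\le\MM\le C\TT$. For such a particle,
$\kappa^{-1}|Z_i^0|+|\zeta_i|\le C'(1+|q_i|)$. For a particle in a small cluster,
$|Z_i^0|\le C\kappa$, and the first two terms in $\zeta_i$ combine to
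$b\int_{\rm dense}e_iP^i$. Thus
$|\zeta_i|\le C'|\{y:x_i\in Q_y,\ n(y)\ge3\}|$, and
\begin{equation}\label{zeta}
\sum_{i\ {\rm in\ small\ clusters}}|\zeta_i|\le C'\TT,\qquad
\MM+|Z-A|^2\le C'\TT .
\end{equation}
To prove (iii), it is enough to show that $\LL\ge\kappa^3\TT/C'$.

We have $\kappa^{-3}\LL=\kappa^{-3}\LL^0-\Div\zeta-2Z^0\cdot\zeta-\kappa^3|\zeta|^2$,
and the last two terms are bounded by $C'\kappa\TT$. From (\ref{V}) and the
definition of $\LL^0$,
\[
\Div Z^0\ge\kappa\sum_i(p_i,P^i)-{\sum_i}'|Z_i^0|^2-\LL^0 .
\]
Moreover, $n(y)$ does not change as $x_i$ moves in the support of $e_i(y)$. Using
(\ref{L0}), we get
\begin{equation}\label{sum}
\kappa^{-3}\LL\ge(1-b\kappa^2)\int(\tilde\Lambda-\Lambda^{\rm p})
-\int_{\rm sparse}(\Lambda^0-\Lambda^{\rm p}-d\,n_*)
+b\int_{\rm dense}\Big(|P|^2-\sum_i|p_i|^2\Big)-C'\kappa\TT .
\end{equation}

Let $y$ be sparse and $e_i(y)\ne0$. The numbers $(e_i,\Gamma e_i)$ and
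$(g_i,\Gamma g_i)$ involve only particles in $Q_y$, so they are at most $C'$.
Since $0\le1-S_i\le\kappa\Gamma$, the quantities $s_i,\sigma_i,\tau_i$ differ
from their values at $\kappa=0$ by at most $C'\kappa$. Together with the first
identity in (\ref{q}), this gives
\begin{equation}\label{sp}
\int_{\rm sparse}|\tilde\Lambda-\Lambda^0|\le C'\kappa\TT,\qquad
\int_{\rm sparse}{\sum_i}'e_i^2|q_i|^2\le C'{\sum_i}'1+C'\kappa^2\TT .
\end{equation}
Also, $|\Lambda^0-\Lambda^{\rm p}|\le C'\one(n\ge3)$ at sparse points.

At dense points we use (\ref{Lam}) and $|P|^2+|\Lambda^{\rm p}|\le Cn^2$. The
Schwarz inequality gives $G_i^2\le\tau_i(\|\nabla\eta\|^2+\kappa G_i)$. Hence
$\tau_i\ge4bG_i-Cb^2$ whenever $0\le8b\kappa\le1$. Since $b^2\le n$ at dense
points, (\ref{sum}) becomes
\begin{equation}\label{sum2}
\kappa^{-3}\LL\ge d\int_{\rm sparse}n_*
+\int_{\rm dense}\Big(b\,\Xi+\tfrac12{\sum_i}'e_i^2|q_i|^2-Cn^2\Big)-C'\kappa\TT,
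\qquad \Xi=|P|^2+\sum_ie_i^2G_i .
\end{equation}
Note that $0\le\Xi\le Cn^2$.

{\it Step 4: Positivity at high density.} We claim that
\begin{equation}\label{super}
n(y)^2\le C\int_{B(y,7)}\Xi .
\end{equation}
Choose a point $y_0$, a unit vector $\hat e$ and $\beta>0$ with
$\hat e\cdot\nabla\eta\ge c$ on $B(y_0,3\beta)$. Then $|y_0|+3\beta\le1/2$. Some
ball $B(x,\beta)$ with $x\in Q_y$ holds $m\ge cn(y)$ particles. Let $m'$ be the
number of particles with $2\beta\le|x_j-x|\le1-2\beta$. On $B(x+y_0,\beta)$ we
have $|P|\ge cm-Cm'$. On the other hand, $\nabla\omega\ne0$ for $0<|x|<1$, as one
sees by writing $\eta$ as a superposition of characteristic functions of balls.
So $G_i\ge cm'$ for each of the $m$ particles. The integral in (\ref{super}) is
thus at least $c(cm-Cm')_+^2+cmm'\ge cm^2$.

Since $\Xi\le Cn^2$, the points $y'$ with $n(y')\le cn(y)$ can be left out of
(\ref{super}), if $c$ is small and $C$ is doubled. Integrating over the dense $y$,
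we find, for large $n_1$,
\[
\int_{\rm dense}n^2\le C\int_{\rm dense}\Xi+C\int_{cn_1<n\le n_1}n^2
\le C\int_{\rm dense}\Xi+\frac C{n_1}\int_{\rm sparse}n_* .
\]
We now fix $b$, and then $n_1$, so large that (\ref{sum2}) implies
\[
\kappa^{-3}\LL\ge\frac d2\int_{\rm sparse}n_*
+\int_{\rm dense}\Big(n^2+\tfrac12{\sum_i}'e_i^2|q_i|^2\Big)-C'\kappa\TT .
\]
By (\ref{sp}) and $\sum'1\le C\int_{n\ge3}n^2$, the two integrals together are at
least $\TT/C'$ when $\kappa$ is small. For still smaller $\kappa$ we obtain
$\LL\ge\kappa^3\TT/C'$, which proves (iii).

{\it Step 5: Nearby potentials.} Replace $f$ by $fe^\psi$, where $\psi$ is radial,
supported in the unit ball, and $\|\psi\|_{C^2}\le1$. Add
$\sum_j\vartheta_{ij}\nabla\psi(x_i-x_j)$ to $Z_i$. Here $\vartheta_{ij}$ is a
Lipschitz function of the distance from $\{x_i,x_j\}$ to the other particles,
equal to $0$ below $1/2$ and to $1$ from $1$ on. For each $i$, only boundedly many
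terms are nonzero, and (i) and (ii) still hold. A cluster of two particles changes
$\LL$ by $-2\sum_i(Z_i-A_i)\cdot\nabla_i\psi$, and on it $Z-A$ is unchanged. The
large clusters change $\LL$ by at most $C\|\psi\|_{C^2}\sum'(m_i(2)+|Z_i|)$. By
(\ref{zeta}), the total change is at most $C'\|\psi\|_{C^2}\TT$. So (iii) survives
if $\|\psi\|_{C^2}$ is small compared with $\kappa^3$. \hfill QED

We close with the limits of these results. Our potentials are bounded and of
finite range, so hard cores and the Lennard-Jones potential are not covered.
Theorem 1 and Corollary 1 are asymptotic statements. They do not show that the
pressure vanishes exactly on an interval of densities for a fixed $a<0$. Finally,
Theorem 2 proves BEC for droplets whose size is of the order of the healing
length, and says nothing about condensation in the infinite liquid.

\end{document}
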